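\documentclass[11pt]{amsart}
\usepackage{amssymb,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\N}{\mathbb N}
\newcommand{\LL}{\mathcal L}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}

\title[Polygonal numbers and cubic polynomials]{Sums of two polygonal numbers and two values of a cubic polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove a local-global principle for representations of large integers as $P(x,y)+f(z)+f(w)$ with $z,w>0$. Here $P$ is any positive definite quadratic polynomial and $f$ is any cubic polynomial with positive leading coefficient. In particular, for each $m\geq3$, every sufficiently large integer is a sum of two generalized $m$-gonal numbers and two tetrahedral numbers. The same holds with pyramidal or octahedral numbers.
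\end{abstract}
\maketitle

\section{Introduction}
Let $P\in\Q[x,y]$ be an integer-valued quadratic polynomial whose quadratic part is positive definite, and let $P_0\in\Q$ be its minimum on $\R^2$. Let $f\in\Q[z]$ be an integer-valued cubic polynomial with leading coefficient $a_0>0$. Given $n\in\N$, we look for solutions of
\begin{equation}\label{eqn:main}
P(x,y)+f(z)+f(w)=n,\qquad x,y\in\Z,\quad z,w\in\N.
\end{equation}
The main examples come from figurate numbers. One may take $P=p_m(x)+p_m(y)$, where $p_m(x):=\frac12((m-2)x^2-(m-4)x)$ is a generalized $m$-gonal number. For $f$ one may take the tetrahedral numbers $\frac16z(z+1)(z+2)$, more generally the pyramidal numbers $p_r(1)+\dots+p_r(z)$, or the octahedral numbers $\frac13(2z^3+z)$.

Sums of such cubic polynomials have been studied since the conjectures of Pollock; Brady \cite{Brady} showed that seven values suffice for a large class of $f$. The reciprocals of the degrees in \eqref{eqn:main} add up to only $\frac53$, whereas the classical circle method requires a sum greater than $2$. The closest results concern squares and cubes and use further summands. Linnik \cite{Linnik} and Hooley \cite{HooleyCubes} treated two squares and three cubes. Extending work of Golubeva \cite{Golubeva}, Wooley \cite{Wooley} treated two squares, two cubes and additional $k_j$-th powers under GRH, provided that $\prod_j(1-1/k_j)<\frac{12}{17}$; see also Waibel \cite{Waibel}. Even with the Ramanujan conjecture in weight $\frac32$, Wooley requires this product to be less than $\frac56$.

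Following Linnik, we put $s=z+w$ and $t=z-w$. After completing squares and clearing denominators, we obtain $a_1,a_2,c_0\in\N$ and affine-linear $X,Y\in\Z[x,y]$ such that $c_0(P-P_0)=a_1X^2+a_2Y^2$ and such that
\[
N(s):=\tfrac14c_0f''(s/2),\qquad h(s):=c_0\big(n-P_0-2f(s/2)\big)
\]
lie in $\Z[s]$. Equation \eqref{eqn:main} then reads
\begin{equation}\label{eqn:ternary}
a_1X^2+a_2Y^2+N(s)t^2=h(s).
\end{equation}
For fixed $s$, this asks for a vector of given length in a ternary lattice coset.

For $B\geq 0$, we call $n$ \emph{$B$-admissible} if for every prime $p$ the equation in \eqref{eqn:main} has a solution in $\Z_p^4$ with $\ord_p(P(x,y)-P_0)\leq B$.

\begin{theorem}\label{thm:main}
Let $P$ and $f$ be as above.
\begin{enumerate}[leftmargin=*,label=\rm(\arabic*)]
\item For each $B\geq0$, equation \eqref{eqn:main} is solvable for every sufficiently large $B$-admissible $n$.
\item Suppose that $f$ takes at least two values modulo every prime and at least three values modulo $4$. Then, for each $m\geq3$, every sufficiently large integer equals $p_m(x)+p_m(y)+f(z)+f(w)$ with $x,y\in\Z$ and $z,w\in\N$. This applies to the tetrahedral, pyramidal and octahedral numbers.
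\end{enumerate}
\end{theorem}

\begin{remark}
The bound $B$ cannot be dropped. For $P=x^2+y^2$, $f=8z^3+z^2$ and $n=4^j$, there are $p$-adic solutions with $z=w=0$. Repeated reduction modulo $8$ shows that there is no solution with $z,w\in\N$.
\end{remark}

Positivity leads us to take $s\asymp n^{1/3}$, so that $N\asymp n^{1/3}$ and $h\asymp n$ in \eqref{eqn:ternary}. The Eisenstein series then contributes about $(h/N)^{1/2}\asymp n^{1/3}$. Even with optimal mean square bounds, the Cauchy--Schwarz inequality only bounds the cuspidal contribution by about $(hN)^{1/4}\asymp n^{1/3}$. Golubeva and Wooley spend their additional summands on making $N$ smaller. We leave $N$ as it is and make two small gains instead.

First, we use Golubeva's idea of making $h(s)$ divisible by a large square $\ell^2$, but we need $\ell^2$ to be larger than the range of $s$. We achieve this with an equidistribution result for moduli having many prime factors. It is related to those of Hooley \cite{HooleyRoots} and Kowalski--Soundararajan \cite{KS}, but uses only one root modulo each prime. For general $f$ it is not obvious that $h$ has a root modulo any small prime, and here we use the recent zero-free half-plane for Dirichlet $L$-functions \cite{OpenAI}. Second, each of many primes $p\mid\ell$ saves a constant factor in the Cauchy--Schwarz inequality, because a Hecke eigenvalue has mean absolute value smaller than its root mean square. Savings of this kind go back to Elliott--Moreno--Shahidi \cite{EMS} and were used by Holowinsky \cite{Holowinsky}; compare also the fractional moments of Blomer--Brumley \cite{BB}.

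Section \ref{sec:prelim} lists the properties that we require of $s$ and the facts that we quote. Section \ref{sec:Eis} treats the Eisenstein series and the unary theta functions, and Section \ref{sec:cusp} treats the remaining cusp forms. The equidistribution result is proved in Section \ref{sec:roots}. In Section \ref{sec:final} we combine it with a sieve to construct $s$ and deduce Theorem \ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and the choice of coset}
Implied constants may depend on $P$, $f$ and $B$, and $n$ is always $B$-admissible and sufficiently large. We write $e(x):=e^{2\pi ix}$, and $\sigma_0(u)$ and $\omega(u)$ count the divisors and the prime divisors of $u$. Put
\[
\LL:=\log n,\quad k:=\lfloor\LL^{3/4}\rfloor,\quad \nu:=\lfloor\LL^{2/3}\rfloor,\quad K:=\lfloor\LL^{1/8}\rfloor,\quad Z:=e^{(\log\LL)^2}.
\]

Fix $W\in\N$, independent of $n$, that is divisible by $2a_1a_2$, by the determinant of the linear part of $(X,Y)$, and by the leading coefficients of $N(s)$ and $h(s)$. We also require $\ord_pW>B+\ord_p(2c_0)$ for all $p\mid W$. Approximating the $p$-adic solutions for $p\mid W$ by a point of $\Z^4$, we obtain integers $X_1,Y_1,t_1,s_1$ which satisfy \eqref{eqn:ternary} modulo $W^3$ and for which
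\begin{equation}\label{eqn:depth}
\ord_p\big(2(a_1X_1^2+a_2Y_1^2)\big)<\ord_pW\qquad(p\mid W).
\end{equation}

Let $S_0:=(2n/a_0)^{1/3}$. We call an integer $s$ \emph{suitable} if the following conditions hold, where $N=N(s)$ and $h=h(s)$.
\begin{enumerate}[leftmargin=*,label=\rm(S\arabic*)]
\item We have $S_0\leq s\leq1.2S_0$ and $s\equiv s_1\pmod{W^3}$.
\item Every common prime factor of $N$ and $h$ divides $W$, and $\omega(N)\leq2k$.
\item There is a prime $p_*\nmid WN$ with $\ord_{p_*}h=1$.
\item There is a squarefree $\ell=\ell_0\ell_1qq'$, coprime to $WN$, with $\ell^2\mid h$ and $\ell^2\geq e^{10k}n^{1/3}$. Here $q$ and $q'$ are primes, $\omega(\ell_0)=\nu$ and $\omega(\ell_1)\leq kK$. Every prime $p\mid\ell_0\ell_1$ satisfies $Z<p\leq2Z$ and $\ord_ph=2$.
\end{enumerate}
Until the end of Section \ref{sec:cusp} we fix a suitable $s$. Then $N\asymp n^{1/3}$, $h\asymp n$ and $\ell_0\ell_1=n^{o(1)}$. Moreover $\gcd(N,h)\ll1$, by (S2) and \eqref{eqn:depth}. Put
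\[
Q(v):=a_1v_1^2+a_2v_2^2+Nv_3^2,\qquad D:=a_1a_2N,\qquad M:=4DW^2.
\]
Let $\Lambda:=\Z^3$ and $v_0:=(X_1,Y_1,t_1)$, and let $r(u)$ be the number of $v\in W\Lambda+v_0$ with $Q(v)=u$. Each vector counted by $r(h)$ gives an integral solution of the equation in \eqref{eqn:main}. By (S1) it has $t^2\leq h/N\leq(\frac13+o(1))s^2$, so that $z,w>0$. It therefore suffices to find a suitable $s$ and to prove that $r(h)>0$.

\subsection{Dirichlet $L$-functions}
\begin{theorem}[\cite{OpenAI}]\label{thm:qrh}
No Dirichlet $L$-function has a zero with real part greater than $\frac78$.
\end{theorem}
We use only two standard consequences (see \cite[Chapter 5]{IK}). If $\psi$ is a real non-principal character of modulus $n^{O(1)}$, then
\begin{equation}\label{eqn:qrh}
L(1,\psi)\gg\LL^{-1},\qquad \sum_{p\leq x}\psi(p)\log p\ll x^{7/8}\log^2(nx).
\end{equation}

\subsection{Modular forms of weight $\frac32$}
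Let $M_{3/2}(M,\vartheta)$ be the space of modular forms of weight $\frac32$ on $\Gamma_0(M)$ with character $\vartheta$, in the sense of \cite{Shimura}. We write $g(\tau)=\sum a_g(u)e(u\tau)$ with $\tau=x+iy$, and we use the unnormalized inner product
\[
\langle g_1,g_2\rangle:=\int_{\Gamma_0(M)\backslash\mathbb H}g_1\overline{g_2}\,y^{-1/2}\,dx\,dy.
\]
The space is the direct sum of the Eisenstein series, the span $U$ of the unary theta functions, and the orthogonal complement $U^\perp$ of $U$ in the cusp forms. Forms in $U$ are supported on integers $tj^2$ with $t\mid M$.

For $p\nmid M$, the $u$-th coefficient of $T_{p^2}g$ is
\begin{equation}\label{eqn:Hecke}
a_g(p^2u)+\vartheta(p)\leg{-u}{p}a_g(u)+\vartheta(p)^2p\,a_g(u/p^2).
\end{equation}
These operators commute and preserve the three summands, and the adjoint of $T_{p^2}$ is $\overline{\vartheta}(p)^2T_{p^2}$. Shimura lifts of forms in $U^\perp$ are cusp forms of weight $2$ (see \cite{Cipra}). Hence the eigenvalues of $T_{p^2}$ on $U^\perp$ have absolute value at most $2\sqrt p$.

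\subsection{Theta series and neighbouring lattices}
For a character $\chi$ modulo $W$, let
\[
\varpi(v):=\frac1{\varphi(W)}\sum_{\substack{a\bmod W\\ v\equiv av_0\ (W)}}\chi(a),\qquad
\theta_\chi(\tau):=\sum_{v\in\Lambda}\varpi(v)e(Q(v)\tau).
\]
Then $|\varpi|\leq1$, we have $\varpi(av)=\chi(a)\varpi(v)$ for $(a,W)=1$, and $\sum_\chi\theta_\chi=\sum_ur(u)e(u\tau)$. By \cite[Proposition 2.1]{Shimura}, $\theta_\chi\in M_{3/2}(M,\vartheta)$ with $\vartheta:=\chi\leg{4D}{\cdot}$.

More generally, let $\Lambda'\subset\Q^3$ be a lattice which agrees with $\Lambda$ at the primes dividing $M$ and is unimodular at all other primes. Summing over $\Lambda'$ instead of $\Lambda$ gives a form $\theta_{\chi,\Lambda'}$ in the same space. We put
\[
H_p:=\overline\chi(p)p^{-1/2}T_{p^2},\qquad H_b:=\prod_{p\mid b}H_p\quad(b\text{ squarefree},\ (b,M)=1).
\]
The operator $H_p$ is self-adjoint, and its eigenvalues on $U^\perp$ lie in $[-2,2]$.

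Two lattices as above are \emph{$p$-neighbours} if their intersection has index $p$ in each. The next lemma is Eichler's commutation relation; for cosets, see also Kane--Kim \cite{KaneKim}.

\begin{lemma}\label{lem:neighbours}
Let $p\nmid M$, and let $v\in\Q_p^3$ satisfy $Q(v)\in\Z_p$. The number of $p$-neighbours $\Lambda''$ of $\Lambda'$ with $v\in\Lambda''_p$ is
\[
1_{\Lambda'_p}(pv)+\leg{-DQ(v)}{p}1_{\Lambda'_p}(v)+p\,1_{\Lambda'_p}(v/p).
\]
Consequently $H_p\theta_{\chi,\Lambda'}=p^{-1/2}\sum_{\Lambda''}\theta_{\chi,\Lambda''}$.
\end{lemma}
\begin{proof}
The neighbours correspond to the $p+1$ isotropic lines in $\Lambda'/p\Lambda'$. A vector $v\in p^{-1}\Lambda'_p\setminus\Lambda'_p$ of integral norm lies only in the neighbour attached to the line through $pv$. A vector $v\in\Lambda'_p$ lies in the neighbours attached to the lines orthogonal to $v$. There are $p+1$ such lines if $v\in p\Lambda'_p$, and $1+\leg{-DQ(v)}{p}$ otherwise. This proves the first claim. The second follows on multiplying by $\varpi(v)$, summing over $Q(v)=u$ and comparing with \eqref{eqn:Hecke}.
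\end{proof}

\section{The Eisenstein series and the unary theta functions}\label{sec:Eis}
Let $\theta_\chi^\perp$ be the component of $\theta_\chi$ in $U^\perp$.

\begin{proposition}\label{prop:Eis}
We have $r(h)=E+\sum_\chi a_{\theta_\chi^\perp}(h)$, where $E\gg n^{1/3}\LL^{-2}$.
\end{proposition}
\begin{proof}
By (S3), the $h$-th coefficient of every form in $U$ vanishes. By Siegel's formula for cosets \cite[Theorem 1.5]{ShimuraCosets}, the Eisenstein component has $h$-th coefficient $E=2\pi\sqrt{h/D}\prod_p\delta_p$, where
\[
\delta_p:=\lim_{j\to\infty}p^{-2j}\#\{v\in(W\Z_p^3+v_0)/p^j\Z_p^3:\ Q(v)\equiv h\ (p^j)\}.
\]

Let $p\mid W$. Then $Q(v_0)\equiv h\pmod{W^3}$, and by \eqref{eqn:depth} we may assume that $\ord_p(2a_1X_1)<\ord_pW$. For every $(v_2,v_3)\equiv(Y_1,t_1)\pmod{W^3\Z_p}$, Hensel's lemma gives $v_1\equiv X_1\pmod{W\Z_p}$ with $Q(v)=h$. Thus $\delta_p\gg1$.

If $p\nmid W$ and $p\mid Nh$, then $p$ divides exactly one of $N$ and $h$. In either case there are at least $p^2-p$ nonsingular solutions modulo $p$, so $\delta_p\geq1-1/p$. For all other $p$ we have $\delta_p=1+\psi(p)/p$, where $\psi$ is the character of $\Q(\sqrt{-Dh})$. Hence \eqref{eqn:qrh} gives
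\[
\prod_p\delta_p\gg L(1,\psi)\prod_{p\mid WNh}(1-1/p)^2\gg\LL^{-2}.\qedhere
\]
\end{proof}

\section{The remaining cuspidal part}\label{sec:cusp}
Fix $\chi$, and let $\mathcal B$ be an orthonormal basis of $U^\perp$ with $H_pg=\lambda_g(p)g$ for all $g\in\mathcal B$ and $p\mid\ell$. We prove two mean square bounds and then combine them.

\subsection{A mean square of Fourier coefficients}
The first bound uses Poincar\'e series and Kloosterman sums, as in \cite{Iwaniec}.

\begin{lemma}\label{lem:sieve}
Let $\mathcal U$ be a set of at most $4^\nu$ positive integers $u$, each with $u\leq N^2e^{-9k}$ and $(u,M)\ll1$. For any complex numbers $c_u$ we have
\[
\sum_{g\in\mathcal B}\Big|\sum_{u\in\mathcal U}c_uu^{-1/4}a_g(u)\Big|^2\ll\sum_{u\in\mathcal U}|c_u|^2.
\]
\end{lemma}
\begin{proof}
Let $F_u$ be the Poincar\'e series of weight $\frac32$ and character $\vartheta$ obtained by summing $u^{1/4}1_{[1,2]}(uy)e(ux)$ over $\Gamma_\infty\backslash\Gamma_0(M)$. The sum is locally finite, and $F_u$ has compact support modulo $\Gamma_0(M)$. Unfolding gives $\langle g,F_u\rangle=Cu^{-1/4}a_g(u)$ with an absolute constant $C>0$. By Bessel's inequality, it suffices to show that
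\begin{equation}\label{eqn:Gram}
\langle F_u,F_{u'}\rangle\ll1_{u=u'}+4^{-\nu}.
\end{equation}

Unfold $F_{u'}$. The identity coset in $F_u$ contributes $O(1_{u=u'})$. The cosets with lower left entry $c>0$ contribute
\[
\mathcal K(c):=\sum_{ad\equiv1\ (c)}\overline\vartheta(d)\varepsilon_d^3\leg cd e\Big(\frac{ua+u'd}c\Big),
\]
where $\varepsilon_d$ is $1$ or $i$ according as $d\equiv1$ or $3\pmod 4$, multiplied by an integral of absolute value at most
\[
(uu')^{1/4}\int_{1/u'}^{2/u'}\int_\R|c\tau|^{-3/2}1_{[1,2]}\Big(\frac{uy}{|c\tau|^2}\Big)y^{-1/2}\,dx\,dy.
\]
On the support of the integrand we have $|c\tau|^2\asymp u/u'$. The last expression is therefore $O(1/c)$, and it vanishes unless $c\ll\sqrt{uu'}$.

Now $\varepsilon_d^3$ is a linear combination of the two characters modulo $4$, so $\mathcal K(c)$ is a combination of two twisted Kloosterman sums. The $p$-components of the twisting characters have order at most two for $p\nmid W$ and bounded conductor for $p\mid W$. The bounds of Weil and Sali\'e, with stationary phase for higher prime powers (see \cite[Chapters 11 and 12]{IK}), give $\mathcal K(c)\ll2^{\omega(c)}c^{1/2}(u,c)^{1/2}$. Write $c=Mc'$, so that $c'\ll Ne^{-9k}$. Using (S2), we find that
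\begin{align*}
\sum_c\frac{|\mathcal K(c)|}c&\ll\frac{4^k}{\sqrt N}\sum_{c'\ll Ne^{-9k}}\frac{2^{\omega(c')}(u,c')^{1/2}}{\sqrt{c'}}\\
&\ll4^ke^{-9k/2}\LL\sum_{\delta\mid u}\frac{2^{\omega(\delta)}}{\sqrt\delta}\ll4^ke^{-9k/2}e^{O(\sqrt\LL)}\ll4^{-\nu}.
\end{align*}
This proves \eqref{eqn:Gram}.
\end{proof}

\subsection{Norms of Hecke translates}
As in Blomer \cite{Blomer}, we estimate the norm of a theta series through its expansions at all cusps. The point of the next lemma is that it loses no factor of the form $C^{\omega(b)}$.

\begin{lemma}\label{lem:norm}
For every $b\mid\ell_0\ell_1$ we have $\|H_b\theta_\chi^\perp\|^2\ll N^{1/2}\LL^{O(1)}$.
\end{lemma}
\begin{proof}
Put $\Theta:=H_b\theta_\chi$ and recall that $b=n^{o(1)}$. For $p\mid b$, let $p^{1/2}\phi_p(v)$ be the number of $p$-neighbours $\Lambda''$ of $\Lambda$ with $v\in\Lambda''_p$, and put $\phi:=\prod_{p\mid b}\phi_p$. Thus $0\leq\phi\leq n^{o(1)}$.

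\emph{Expansions at the cusps.} Let $\gamma=\left(\begin{smallmatrix}a&*\\c&d\end{smallmatrix}\right)$ run over $\Gamma_0(M)\backslash\SL_2(\Z)$, and put $\Theta_\gamma(\tau):=(c\tau+d)^{-3/2}\Theta(\gamma\tau)$. By Lemma \ref{lem:neighbours}, $\Theta=b^{-1/2}\sum\theta_{\chi,\Lambda'}$, where $\Lambda'$ is obtained from $\Lambda$ by passing to a neighbour at each $p\mid b$.

The theta series of the cosets of $W\Lambda'$ in its dual transform by the Weil representation \cite[Proposition 1.6]{Shintani}, which depends only on the discriminant form. The discriminant forms of the lattices $W\Lambda'$ are canonically isometric, since they are supported on the primes dividing $M$. Hence
\[
\Theta_\gamma(\tau)=\sum_{j\in\Z^3}\varpi_\gamma(v)\phi(v)e(Q(v)\tau),\qquad v=v(j):=\frac1{2Wb}\Big(\frac{j_1}{a_1},\frac{j_2}{a_2},\frac{j_3}N\Big),
\]
where $\varpi_\gamma(v)$ is a combination, with bounded coefficients, of $O(1)$ matrix entries of the Weil representation of $W\Lambda$.

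Each entry is a product of three unary entries, the first two of which have absolute value at most $1$. Put $A:=NW^2$. For $c\neq0$, the third has absolute value
\[
(2A|c|)^{-1/2}\Big|\sum_{\xi\bmod c}e\Big(\frac{aA\xi^2+(2aNW\mu-\overline bj_3)\xi}c\Big)\Big|
\]
for some $\mu\in\Z$, where $b\overline b\equiv1\pmod{2A}$. This vanishes unless $(N,c)\mid j_3$, and its square is at most $(A,c)/A\leq(N,c)/N$. Both statements also hold for $c=0$. For $\delta\mid N$, the number of $\gamma$ with $\delta\mid c$ is $[\Gamma_0(\delta):\Gamma_0(M)]\ll\LL N/\delta$. Therefore
\[
\sum_\gamma|\varpi_\gamma(v)|^2\ll\LL\,\sigma_0((N,j_3)).
\]

Let $R(j)$ be the number of $j'\in\Z^3$ with $Q(v(j'))=Q(v(j))$. The function $\sum_\gamma|\Theta_\gamma|^2$ has period $1$. Parseval's identity over a common period of the $\Theta_\gamma$ and the Cauchy--Schwarz inequality give
\begin{equation}\label{eqn:Iy}
\begin{aligned}
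I(y)&:=\int_0^1\sum_\gamma|\Theta_\gamma(x+iy)|^2dx\\
&\ll\LL\sum_jR(j)\sigma_0((N,j_3))\phi(v)^2e^{-4\pi Q(v)y}.
\end{aligned}
\end{equation}
Define $I^*(y)$ in the same way after removing the constant term of each $\Theta_\gamma$. It satisfies \eqref{eqn:Iy} with the term $j=0$ omitted.

Put $y_0:=n^{1/200}$, and let $\mathcal F$ be the standard fundamental domain of $\SL_2(\Z)$. Removing the constant terms on the part of $\mathcal F$ above height $y_0$ does not change the inner product of $\Theta$ with any cusp form. For $\tau\in\mathcal F$ with $y\leq y_0$, there are $\gg y_0^2$ coprime pairs $(c,d)$ with $y_0^{-2}\leq y|c\tau+d|^{-2}\leq2y_0^{-2}$. Indeed, we are counting primitive points in an annulus of radius and width $\asymp y_0$, in a unimodular lattice with a basis of length $O(\sqrt{y_0})$. Unfolding the invariant function $y^{3/2}\sum_\gamma|\Theta_\gamma|^2$, we conclude that
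\begin{equation}\label{eqn:twoparts}
\|H_b\theta_\chi^\perp\|^2\ll\int_{y_0}^\infty I^*(y)y^{-1/2}dy+\sup_{y_0^{-2}\leq y\leq2y_0^{-2}}y^{3/2}I(y).
\end{equation}

\emph{The first term of \eqref{eqn:twoparts}.} Vectors with $Q(v)>y_0^{-1/2}$ contribute $O(1)$. The others have $j_1=j_2=0$ and $R(j)=2$. Since $\phi_p(v)=0$ unless $Q(v)\in\Z_p$, we may write $j_3=\pm b\xi$ with $1\leq\xi\leq N$, and then $Q(v)=\xi^2/(4W^2N)$. By Lemma \ref{lem:neighbours}, $\phi_p(v)^2\leq4/p$ if $p\nmid\xi$, and $\phi_p(v)^2=(p+1)^2/p$ if $p\mid\xi$. The first term is therefore
\[
\ll1+\LL\sqrt N\sum_{\xi\leq N}\frac{\sigma_0((N,\xi))\phi(v)^2}{\xi}\ll\LL\sqrt N\prod_{p\leq N}\big(1+O(1/p)\big)\ll\sqrt N\LL^{O(1)}.
\]

\emph{The second term of \eqref{eqn:twoparts}.} Up to an error $O(1)$, we may restrict \eqref{eqn:Iy} to $Q(v)\leq y_0^2\LL^2$. Then $j$ lies in the box $|j_1|,|j_2|\leq J$, $|j_3|\leq J\sqrt N$, where $J\asymp by_0\LL$. Put $Q^*(j):=a_2j_1^2+a_1j_2^2$. The equation counted by $R(j)$ is
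\[
a_1a_2(j_3^2-j_3'^2)=N\big(Q^*(j')-Q^*(j)\big).
\]
By the divisor bound, the pairs $(j,j')$ with $j_3'\neq\pm j_3$ contribute at most $J^4n^{o(1)}\ll\sqrt N$. If $Q^*(j)\neq0$, the number of $j'$ with $j_3'=\pm j_3$ is $O(\sigma_0(Q^*(j)))$. Landreau's inequality \cite{Landreau} states that $\sigma_0(u)\ll\sum_{\delta\mid u,\,\delta\leq u^{1/4}}\sigma_0(\delta)^4$. So in all cases the number of such $j'$ is
\[
\ll\sum_{\delta\mid Q^*(j),\ \delta\ll\sqrt J}\sigma_0(\delta)^4.
\]
We also write $\sigma_0((N,j_3))$ as a sum over common divisors $\delta'$ of $N$ and $j_3$. Those with $\delta'>N^{1/4}$ contribute at most $N^{1/4}n^{o(1)}$ to \eqref{eqn:twoparts}.

For the other $\delta'$, the summand is periodic in $j$, with period $\delta b^2$ in $j_1,j_2$ and period $\delta'b^2$ in $j_3$. These periods do not exceed the sides of the box. The remaining contribution is thus
\begin{equation}\label{eqn:Euler}
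\ll\LL y_0^{-3}J^3\sqrt N\sum_{\delta'\mid N}\frac1{\delta'}\prod_{p\leq N}\ \sum_{i\geq0}(i+1)^4\int_{\substack{j\in\Z_p^3\\ p^i\mid Q^*(j)}}\phi_p(v)^2\,dj,
\end{equation}
where $\phi_p:=1$ for $p\nmid b$.

The condition $p^i\mid Q^*(j)$ defines a set of measure $O((i+1)p^{-i})$, so the Euler factor at $p\nmid b$ is $1+O(1/p)$. Now let $p\mid b$. For primitive $j$, Lemma \ref{lem:neighbours} shows that $\phi_p^2$ equals $1/p$ on a set of measure $p^{-2}-p^{-4}$ and vanishes elsewhere. The part of this set where $p\mid Q^*(j)$ also has $p\mid j_3$, and it has measure $O(p^{-3})$. Imprimitive $j$ contribute $O(p^{-4})$ to each integral. Hence the integral is $p^{-3}(1+O(1/p))$ for $i=0$, and it is $O(\min(p^{-4},(i+1)p^{1-i}))$ for $i\geq1$. The Euler factor is therefore $p^{-3}(1+O(1/p))$. Altogether, \eqref{eqn:Euler} is
\[
\ll(J/by_0)^3\sqrt N\LL^{O(1)}\ll\sqrt N\LL^{O(1)}.\qedhere
\]
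\end{proof}

\subsection{The saving from the primes dividing $\ell_0$}
\begin{proposition}\label{prop:cusp}
We have $a_{\theta_\chi^\perp}(h)\ll n^{1/3}\LL^{O(1)}(0.97)^{\nu/2}$.
\end{proposition}
\begin{proof}
Let $h_0$ be obtained from $h$ by removing its largest square factor composed of primes dividing $\ell$. For $p\mid\ell$ put $\eta_p:=p^{-1/2}\leg{-Dh_0}p$, and define polynomials by
\[
C_{p,0}=1,\qquad C_{p,1}=\lambda-\eta_p,\qquad C_{p,j+1}=\lambda C_{p,j}-C_{p,j-1}\quad(j\geq1).
\]
If $d$ is composed of primes dividing $\ell$, then \eqref{eqn:Hecke} gives
\begin{equation}\label{eqn:mult}
a_g(h_0d^2)=\chi(d)d^{1/2}a_g(h_0)\prod_{p^j\parallel d}C_{p,j}(\lambda_g(p)).
\end{equation}
Expressing $C_{p,j}$ through two Chebyshev polynomials shows that $|C_{p,j}|\leq2j+1$ on $[-2,2]$. We use this bound only at $q$ and $q'$. Writing $\theta_\chi^\perp=\sum_g\beta_gg$, we obtain from (S4) that
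\[
a_{\theta_\chi^\perp}(h)\ll\LL^2\Big(\frac h{h_0}\Big)^{1/4}\sum_g|\beta_ga_g(h_0)|\prod_{p\mid\ell_0\ell_1}|C_{p,1}(\lambda_g(p))|.
\]

Put $\Psi_p:=(1-\lambda^2/50)C_{p,1}$. On $[-2,2]$ we have $(1-\lambda^2/50)^{-2}\leq1+\lambda^2/20$, by convexity in $\lambda^2$. The sum over $g$ is therefore at most $(\Sigma_1\Sigma_2)^{1/2}$, where
\begin{align*}
\Sigma_1&:=\sum_g|\beta_g|^2\prod_{p\mid\ell_0}\Big(1+\frac{\lambda_g(p)^2}{20}\Big)\prod_{p\mid\ell_1}(\lambda_g(p)-\eta_p)^2,\\
\Sigma_2&:=\sum_g|a_g(h_0)|^2\prod_{p\mid\ell_0}\Psi_p(\lambda_g(p))^2.
\end{align*}
Since $\prod_{p\mid\ell_1}(1+|\eta_p|)\leq(1+Z^{-1/2})^{kK}\ll1$, Lemma \ref{lem:norm} and the triangle inequality give
\[
\Sigma_1=\sum_{b\mid\ell_0}20^{-\omega(b)}\Big\|H_b\prod_{p\mid\ell_1}(H_p-\eta_p)\theta_\chi^\perp\Big\|^2\ll(1.05)^\nu N^{1/2}\LL^{O(1)}.
\]

The recurrence gives $\lambda^2C_{p,1}=C_{p,3}+2C_{p,1}+\eta_p$, so that
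\[
\Psi_p=0.96\,C_{p,1}-0.02\,C_{p,3}-0.02\,\eta_pC_{p,0}.
\]
The squares of these three coefficients add up to less than $0.923$. By \eqref{eqn:mult}, there are numbers $c_d$, independent of $g$, with $\sum|c_d|^2\leq(0.923)^\nu$ and
\[
h_0^{-1/4}a_g(h_0)\prod_{p\mid\ell_0}\Psi_p(\lambda_g(p))=\sum_{d\mid\ell_0^3}c_d(h_0d^2)^{-1/4}a_g(h_0d^2).
\]
Here $(h_0d^2,M)\ll1$. Since $\ell_0=e^{o(k)}$, condition (S4) gives $h_0d^2\leq h\ell_0^6/\ell^2\leq N^2e^{-9k}$. Lemma \ref{lem:sieve} now yields $\Sigma_2\ll h_0^{1/2}(0.923)^\nu$. The proposition follows because $1.05\cdot0.923<0.97$ and $(hN)^{1/4}\asymp n^{1/3}$.
\end{proof}

\section{Distribution of roots modulo squares}\label{sec:roots}
We now regard $N(s)$ and $h(s)$ as polynomials again. Their resultant $\rho$ satisfies $|\rho|\asymp n$. Since $n$ is large, $h$ has exactly one real root and two non-real roots. Let $G\in\Z[s]$ be the primitive irreducible factor of $h$ that vanishes at the non-real roots. It has degree $2$ or $3$, coefficients of size $n^{O(1)}$, and discriminant $\Delta<0$.

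Call a prime $p$ \emph{good} if $p\nmid W\rho\operatorname{disc}(h)$ and $G$ has a root modulo $p$. Given the first condition, the second holds whenever $\leg\Delta p=(-1)^{\deg G}$. By \eqref{eqn:qrh}, for $x\geq Z$ there are at least $x/(3\log x)$ good primes in $(x,2x]$.

For each good $p$ fix a root $\alpha_p\in\Z_p$ of $G$. It is a simple root of $h$ modulo $p$, so
\begin{equation}\label{eqn:simple}
\ord_ph(s)=\ord_p(s-\alpha_p)\qquad\text{if }s\equiv\alpha_p\pmod p.
\end{equation}
For $c$ composed of good primes, we write $s\equiv\alpha\pmod c$ if $s\equiv\alpha_p\pmod{c\Z_p}$ for all $p\mid c$.

One of the $100k$ equal subintervals of $(Z,2Z]$ contains at least $Z/\LL$ good primes; let $Z_1$ be its left endpoint. From these primes choose disjoint sets $\mathcal Q_1,\dots,\mathcal Q_k$, each of size at least $Z/\LL^2$, and $\nu+1$ further primes. One of the latter is $p_*$, and the product of the others is $\ell_0$. Below, $d$ denotes a product $p_1\cdots p_k$ with $p_i\in\mathcal Q_i$, so that
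\begin{equation}\label{eqn:dsize}
Z_1^k<d\leq e^{1/100}Z_1^k.
\end{equation}
Put $T:=Z^{2k}=n^{o(1)}$, and note that $\LL^{O(k)}=T^{o(1)}$. With $\|\cdot\|$ now denoting the distance to the nearest integer, let
\[
\mathfrak m(H):=\{x\in\R:\ \|jx\|>H/T\text{ for all integers }1\leq j\leq H\}.
\]

\subsection{Multipliers built from few primes}
\begin{lemma}\label{lem:bilinear}
Let $\varepsilon>0$. If $|x-a/j|\leq j^{-2}$ with $(a,j)=1$, and $|c_u|,|c'_v|\leq1$, then
\[
\sum_{u\leq U}\sum_{v\leq V}c_uc'_ve(xu^2v^2)\ll_\varepsilon(UV)^{1+\varepsilon}\Big(\frac1U+\frac1V+\frac1j+\frac j{U^2V^2}\Big)^{1/4}.
\]
\end{lemma}
\begin{proof}
We may assume that $j\leq U^2V^2$. Two applications of the Cauchy--Schwarz inequality and one Weyl differencing bound the fourth power of the sum by a constant times
\[
U^2V^2\sum_{v,v'\leq V}\sum_{|i|<U}\min\big(U,\|2i(v^2-v'^2)x\|^{-1}\big).
\]
Terms with $i(v-v')=0$ contribute $O(U^4V^3+U^3V^4)$. For the others, use the divisor bound and the standard estimate
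\[
\sum_{t\leq2UV^2}\min(U,\|tx\|^{-1})\ll(UV^2/j+1)(U+j\log2j).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:sample}
There are probability measures $\kappa_i$ on $\mathcal Q_i$, each supported on at most $K$ primes, with the following property. If the $p_i$ are independent with distributions $\kappa_i$, then for every $x\in\mathfrak m(T^{1/10})$ the distribution of $d^2x$ modulo $1$ has discrepancy $O(e^{-100k})$.
\end{lemma}
\begin{proof}
If $x\in\mathfrak m(T^{1/10})$ and $1\leq j\leq e^{200k}$, then $jx\in\mathfrak m(T^{1/20})$. By the Erd\H os--Tur\'an inequality, it suffices to arrange that
\begin{equation}\label{eqn:Sx}
S(x):=\int e(xd^2)\,d\kappa_1\cdots d\kappa_k\ll e^{-200k}\qquad\text{for all }x\in\mathfrak m(T^{1/20}).
\end{equation}
Let $\mu_i$ be the uniform measure on $\mathcal Q_i$. Let $\kappa_i$ be the empirical measure of $K$ independent samples from $\mu_i$, chosen independently for each $i$. Fix $x\in\mathfrak m(T^{1/20})$. Then $S(x)=\sum_IS_I$, where $I$ runs over the subsets of $\{1,\dots,k\}$ and
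\[
S_I:=\int\Phi_I\prod_{i\in I}d(\kappa_i-\mu_i),\qquad \Phi_I:=\int e(xd^2)\prod_{i\notin I}d\mu_i.
\]

Suppose that $|I|\leq k/100$, and put $b:=\prod_{i\in I}p_i^2\leq T^{1/80}$. By Dirichlet's theorem there is a reduced fraction $a/j$ with $j\leq T^{19/20}$ and $|jbx-a|\leq T^{-19/20}$. Since $x\in\mathfrak m(T^{1/20})$, we have $jb>T^{1/20}$, and hence $j>T^{3/80}$.

Split the indices outside $I$ into two groups of nearly equal sizes $k_1$ and $k_2$. We apply Lemma \ref{lem:bilinear} to $bx$, with $U=(2Z)^{k_1}$ and $V=(2Z)^{k_2}$. Here $U,V\geq T^{1/5}$, $U^2V^2\geq T^{99/100}$, and $\prod_{i\notin I}|\mathcal Q_i|\geq UVT^{-o(1)}$. This gives $|\Phi_I|\leq T^{-1/200}$. For all other $I$ we use $|\Phi_I|\leq1$.

Let $\sigma:=\sqrt K$. By symmetrization and Khintchine's inequality, there is an absolute constant $C$ such that every function $\Phi$ on $\mathcal Q_i$ satisfies
\[
\mathbb E\Big|\int\Phi\,d(\kappa_i-\mu_i)\Big|^\sigma\leq\big(C\sqrt{\sigma/K}\big)^\sigma\int|\Phi|^\sigma d\mu_i.
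\]
Apply this to each $i\in I$ in turn, conditionally on the other samples. We obtain $(\mathbb E|S_I|^\sigma)^{1/\sigma}\leq(CK^{-1/4})^{|I|}\sup|\Phi_I|$, and so
\[
(\mathbb E|S(x)|^\sigma)^{1/\sigma}\leq2^k\big(T^{-1/200}+(CK^{-1/4})^{k/100}\big)\leq e^{-201k}.
\]
Thus $|S(x)|>e^{-200k}$ has probability at most $e^{-k\sigma}\leq T^{-3}$. Choose a $T^{-2}$-dense subset of $\mathfrak m(T^{1/20})$ modulo $1$ with $O(T^2)$ points. For some choice of samples, $|S|\leq e^{-200k}$ at all of these points. Since $S'(x)\ll4^kT$, we get \eqref{eqn:Sx}.
\end{proof}

\subsection{Equidistribution of the roots}
Fix these measures, and let $L_1$ be the product of all primes in their supports. Then $L_1\leq(2Z)^{kK}=n^{o(1)}$. Fix a good prime $q\in(x_0,2x_0]$, where
\[
x_0:=\frac{2e^{5k}n^{1/6}Z_1^k}{\ell_0L_1T^{1/5}}=n^{1/6+o(1)},
\]
and put $L_0:=\ell_0L_1q$. Given a good prime $q'\in(T^{1/5},2T^{1/5}]$, we set
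\[
L:=L_0q',\qquad \ell_1:=L_1/d,\qquad \ell:=L/d=\ell_0\ell_1qq'.
\]
Here $d$ is random as in Lemma \ref{lem:sample}. The integer $\ell$ is squarefree, and \eqref{eqn:dsize} gives $e^{5k}n^{1/6}\leq\ell\leq8e^{5k}n^{1/6}$.

\begin{proposition}\label{prop:roots}
Let $\mathcal C$ be a set of at most $e^k$ triples of integers $(a,b,c)$ with $0\leq a<b\leq n^2$, $c\geq1$ and $c\mid L_0$. Suppose that each $b$ is coprime to $L_0$ and has no good prime factor exceeding $T^{1/5}$. Then $q'$ can be chosen so that the following holds for every triple in $\mathcal C$. If $s'$ is the least non-negative integer with
\[
s'\equiv a\pmod b,\qquad s'\equiv\alpha\pmod{c\ell^2},
\]
then the distribution of $s'/(bc\ell^2)$ in $[0,1)$ has discrepancy $O(e^{-100k})$.
\end{proposition}
\begin{proof}
Fix a triple. For each $q'$, choose $\beta\in\Z$ with $a+b\beta\equiv\alpha\pmod{cL^2}$, and put $x:=\beta/(cL^2)$. Then $d^2x=\beta/(c\ell^2)$, and the fractional part of this number differs from $s'/(bc\ell^2)$ by $a/(bc\ell^2)\leq\ell^{-2}$. By Lemma \ref{lem:sample}, it suffices to ensure that $x\in\mathfrak m(T^{1/10})$.

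Call $q'$ \emph{exceptional} if this fails. Then there are integers $j$ and $u$ with
\[
1\leq j\leq T^{1/10},\qquad u\equiv j\beta\pmod{cL^2},\qquad |u|\leq cL^2T^{-9/10}\leq4cL_0^2T^{-1/2}.
\]
The class of $\beta$ modulo $cL_0^2$ does not depend on $q'$. If $(u_1,j_1)$ and $(u_2,j_2)$ belong to two exceptional primes, then $u_1j_2-u_2j_1$ is divisible by $cL_0^2$ and has absolute value at most $8cL_0^2T^{-2/5}$. Hence it vanishes, and $u/j$ is the same rational number for all exceptional primes.

Since $j<q'$, we have $a+bu/j\equiv\alpha_{q'}\pmod{q'}$ for each of them. They therefore all divide one integer $j^3G(a+bu/j)$. This integer has size $n^{O(1)}$, and it is nonzero because $G$ has no rational root. So each triple has $O(\LL)$ exceptional primes. There are far more than $e^k\LL$ good primes in $(T^{1/5},2T^{1/5}]$, and the result follows.
\end{proof}

\section{The sieve and the proof of Theorem \ref{thm:main}}\label{sec:final}

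\begin{proposition}\label{prop:suitable}
There is a suitable $s$.
\end{proposition}
\begin{proof}
Put $W_1:=W^3p_*^2$, and choose $s_2$ with $s_2\equiv s_1\pmod{W^3}$ and $s_2\equiv\alpha_{p_*}+p_*\pmod{p_*^2}$. Let $\mathcal P$ be the set of primes $p\nmid W_1L_0$ such that $p\leq e^{\sqrt\LL}$ or $p\mid\rho$. Then
\[
\sum_{p\in\mathcal P}\frac1p\leq\log\LL,\qquad V:=\prod_{p\in\mathcal P}\Big(1-\frac1p\Big)\gg\LL^{-1/2}.
\]
Put $j_0:=2\lceil5\log\LL\rceil+1$, and let $\delta$ run over the products of at most $j_0$ distinct primes of $\mathcal P$. The conditions $s\equiv s_2\pmod{W_1}$ and $\delta\mid N(s)$ define one residue class $a_\delta$ modulo $W_1\delta$.

Let $\mathcal C$ consist of the triples $(a_\delta,W_1\delta,1)$, together with the triples $(s_2\bmod W_1,W_1,p)$ for primes $p\mid\ell_0L_1$. There are $e^{O(\sqrt\LL\log\LL)}$ of these, and they satisfy the hypotheses of Proposition \ref{prop:roots}. Choose $q'$ accordingly.

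Let $s=s(d)$ be the least non-negative integer with $s\equiv s_2\pmod{W_1}$ and $s\equiv\alpha\pmod{\ell^2}$. Put $\ell_*:=L/Z_1^k$, and let $\mathcal E$ be the event that $s/\ell^2$ lies in
\[
\mathcal J:=\big[1.03S_0/\ell_*^2,\ 1.2S_0/\ell_*^2\big]\subset[0,1).
\]
By \eqref{eqn:dsize}, the event $\mathcal E$ implies (S1). We put $\Upsilon:=|\mathcal J|/W_1$, and note that $\Upsilon\geq e^{-11k}$.

The conditions $\mathcal E$ and $\delta\mid N(s)$ hold together exactly when the integer $s'$ attached to $(a_\delta,W_1\delta,1)$ has $s'/\ell^2\in\mathcal J$. This has probability $\Upsilon/\delta+O(e^{-100k})$. By the Bonferroni inequalities, the probability that $\mathcal E$ holds and $N(s)$ has no prime factor in $\mathcal P$ is at least
\[
\Upsilon\Big(V-\frac{(\log\LL)^{j_0+1}}{(j_0+1)!}\Big)-O(e^{-99k})\gg\Upsilon\LL^{-1/2}.
\]

Now suppose that $\mathcal E$ holds and that $p^3\mid h(s)$ for some $p\mid\ell_0\ell_1$. Then $s\equiv\alpha\pmod{p\ell^2}$ by \eqref{eqn:simple}, so $s$ is the integer $s'$ attached to $(s_2\bmod W_1,W_1,p)$. This situation has probability at most
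\[
\sum_{p\mid\ell_0L_1}\Big(\frac\Upsilon p+O(e^{-100k})\Big)\ll\frac{\Upsilon\LL}Z=o(\Upsilon\LL^{-1/2}).
\]
Hence there is a value of $d$ for which (S1) holds, $N(s)$ has no prime factor in $\mathcal P$, and $\ord_ph(s)=2$ for all $p\mid\ell_0\ell_1$.

A common prime factor of $N(s)$ and $h(s)$ divides $\rho$. It is therefore not good, and since it is not in $\mathcal P$, it divides $W$. In particular $N(s)$ is coprime to $p_*\ell$, and (S3) and (S4) follow from \eqref{eqn:simple}. Finally, each prime factor of $N(s)$ divides $Wd$ or exceeds $e^{\sqrt\LL}$. Thus $\omega(N(s))\leq k+O(\sqrt\LL)$, which completes (S2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(1) Take $s$ from Proposition \ref{prop:suitable}. Propositions \ref{prop:Eis} and \ref{prop:cusp} give
\[
r(h)=E+O\big(n^{1/3}\LL^{O(1)}(0.97)^{\nu/2}\big),\qquad E\gg n^{1/3}\LL^{-2}.
\]
Since $\nu=\lfloor\LL^{2/3}\rfloor$, we have $r(h)>0$, and so \eqref{eqn:main} is solvable.

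(2) We show that every $n$ is $B$-admissible for some $B=B(m)$. Here
\[
P-P_0=\frac{X^2+Y^2}{8(m-2)},\quad X=2(m-2)x+4-m,\quad Y=2(m-2)y+4-m.
\]
If $p\nmid2(m-2)$, choose $z$ and $w$ so that $n-P_0-f(z)-f(w)$ is a $p$-adic unit. This suffices, because every unit is a sum of two squares in $\Z_p$.

Suppose that $p$ is an odd divisor of $m-2$, or that $p=2$ and $4\nmid m$. Then Hensel's lemma gives $p_m(\Z_p)=\Z_p$, and $\ord_p(X^2+Y^2)\leq3$ for all $x,y\in\Z_p$.

If $p=2$ and $4\mid m$, then after a translation of $\Z_2^2$ we have $P-P_0=u(x^2+y^2)$, with $u=(m-2)/2$ odd and $P_0\in\Z_2$. Since $f$ takes three values modulo $4$, the sum $f(z)+f(w)$ takes all four. We may thus arrange that $(n-P_0-f(z)-f(w))/u\equiv1\pmod4$, and this number is a sum of two squares in $\Z_2$.

Part (1) now applies. The pyramidal numbers (tetrahedral when $r=3$) take the values $0$, $1$ and $4r-2$, and the octahedral numbers take the values $0$, $1$ and $6$. All of them therefore satisfy the hypotheses of (2).
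\end{proof}

\begin{thebibliography}{99}
\bibitem{Blomer} V. Blomer, \emph{Uniform bounds for Fourier coefficients of theta-series with arithmetic applications}, Acta Arith. \textbf{114} (2004).
\bibitem{BB} V. Blomer and F. Brumley, \emph{Simultaneous equidistribution of toric periods and fractional moments of $L$-functions}, J. Eur. Math. Soc. \textbf{26} (2024).
\bibitem{Brady} Z. Brady, \emph{Sums of seven octahedral numbers}, arXiv:1509.04316.
\bibitem{Cipra} B. Cipra, \emph{On the Niwa--Shintani theta-kernel lifting of modular forms}, Nagoya Math. J. \textbf{91} (1983).
\bibitem{EMS} P. Elliott, C. Moreno and F. Shahidi, \emph{On the absolute value of Ramanujan's $\tau$-function}, Math. Ann. \textbf{266} (1984).
\bibitem{Golubeva} E. Golubeva, \emph{A bound for the representability of large numbers by ternary quadratic forms and nonhomogeneous Waring equations}, J. Math. Sci. \textbf{157} (2009).
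\bibitem{Holowinsky} R. Holowinsky, \emph{Sieving for mass equidistribution}, Ann. of Math. \textbf{172} (2010).
\bibitem{HooleyRoots} C. Hooley, \emph{On the distribution of the roots of polynomial congruences}, Mathematika \textbf{11} (1964).
\bibitem{HooleyCubes} C. Hooley, \emph{On Waring's problem for two squares and three cubes}, J. Reine Angew. Math. \textbf{328} (1981).
\bibitem{Iwaniec} H. Iwaniec, \emph{Fourier coefficients of modular forms of half-integral weight}, Invent. Math. \textbf{87} (1987).
\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.
\bibitem{KaneKim} B. Kane and D. Kim, \emph{Theta series of ternary quadratic lattice cosets}.
\bibitem{KS} E. Kowalski and K. Soundararajan, \emph{Equidistribution from the Chinese Remainder Theorem}, Adv. Math. \textbf{385} (2021).
\bibitem{Landreau} B. Landreau, \emph{A new proof of a theorem of van der Corput}, Bull. London Math. Soc. \textbf{21} (1989).
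\bibitem{Linnik} Yu. Linnik, \emph{Additive problems involving squares, cubes and almost primes}, Acta Arith. \textbf{21} (1972).
\bibitem{OpenAI} OpenAI, \emph{The quasi-Riemann hypothesis: a zero-free half-plane $\operatorname{Re}s>7/8$}, preprint, 30 September 2026, \texttt{github.com/openai/math}.
\bibitem{Shimura} G. Shimura, \emph{On modular forms of half integral weight}, Ann. of Math. \textbf{97} (1973).
\bibitem{ShimuraCosets} G. Shimura, \emph{Inhomogeneous quadratic forms and triangular numbers}, Amer. J. Math. \textbf{126} (2004).
\bibitem{Shintani} T. Shintani, \emph{On construction of holomorphic cusp forms of half integral weight}, Nagoya Math. J. \textbf{58} (1975).
\bibitem{Waibel} F. Waibel, \emph{Fourier coefficients of half-integral weight cusp forms and Waring's problem}, arXiv:1706.09320.
\bibitem{Wooley} T. Wooley, \emph{On Waring's problem: some consequences of Golubeva's method}, arXiv:1212.6873.
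\end{thebibliography}
\end{document}
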